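\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\disc}{disc}
\newtheorem*{main}{Main Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}

\title[Polynomial values with small radical]{Polynomial values with small radical, large primes and repulsion between factorisations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $f$ be an integer polynomial of degree $d$ without repeated roots. Only $O(R^{\kappa})$ integers $n$, of whatever size, satisfy $\rad f(n)\leq R$, where $\kappa\to 0$ as $d\to\infty$.
\end{abstract}
\maketitle

The {\em radical} $\rad m$ of a non-zero integer $m$ is the product of the primes dividing it; we put $\rad 0=\infty$. It equals $|m|$ exactly when $m$ is square-free. The belief that polynomials often take square-free values is thus part of a broader belief, namely, that a value of a polynomial can hardly ever have a small radical.

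Let $f\in\Z[x]$ have degree $d\geq 3$ and no repeated roots. How many integers $n$ satisfy $\rad f(n)\leq R$? There are $\gg R^{1/d}$ of them, since all small $n$ qualify. Langevin \cite{La} and Granville \cite{Gr} showed that the $abc$ conjecture implies
\begin{equation}\label{eq:abc}
\rad f(n)\gg |n|^{d-1-\epsilon},
\end{equation}
and so there should be at most $O(R^{1/(d-1)+\epsilon})$. It is by way of \eqref{eq:abc} that $abc$ settles the problem of square-free values in every degree.

Without $abc$, square-free values were obtained for cubics by Erd\H{o}s \cite{Er} and Hooley \cite{Ho}, for cubics at prime arguments by Helfgott (\cite{He1}, \cite{He2}; see also Reuss \cite{Re}), and recently for quartics by OpenAI \cite{OA}. In general degree, Browning \cite{Br} obtained values free of $k$th powers for $k\geq (3d+1)/4$. Such a value has radical at least about $|n|^{4/3}$, an exponent that does not grow with $d$.

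As for our question, Evertse \cite{Ev} proved the following. If an integral binary form $F$ has at least three distinct linear factors over $\mathbb{C}$, then the number of coprime pairs $(x,y)$ for which $F(x,y)$ is composed of $s$ given primes is at most $C_F^{s+1}$. Summing over the possible radicals, we get
\begin{equation}\label{eq:ev}
|\{(x,y)\ \text{coprime}:\ \rad F(x,y)\leq R\}|\ll_{F,\epsilon} R^{1+\epsilon}.
\end{equation}
If $F$ has many factors over $\Q$, one does better by applying \eqref{eq:ev} to a few of them. For irreducible $F$, I know of no earlier bound whose exponent tends to $0$ with the degree, as it should. Here is one.

\begin{main}
There is an absolute constant $C$ such that the following holds for all $d\geq 3$ and $R,N\geq 1$, with
\[\kappa=C\,\frac{\log\log d}{\log d}.\]
\begin{enumerate}
\item[(a)] If $f\in\Z[x]$ has degree $d$ and no repeated roots, then
\[|\{n\in\Z:\ \rad f(n)\leq R\}|\ll_f R^{\kappa}.\]
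\item[(b)] If $F\in\Z[x,y]$ is a form of degree $d$ without repeated factors, then
\[|\{(x,y)\ \text{coprime}:\ |x|,|y|\leq N,\ \rad F(x,y)\leq R\}|\ll_F (NR)^{\kappa}.\]
\end{enumerate}
\end{main}

There is no restriction on the size of $n$ in (a). Taking $R$ to be a power of $N$, we obtain an unconditional weak form of \eqref{eq:abc} outside a very small set.

\begin{cor}
Let $\epsilon>0$. For all but $O_f(N^{\epsilon})$ integers $|n|\leq N$,
\[\rad f(n)>N^{\epsilon\log d/(C\log\log d)}.\]
In particular, if $\epsilon<1$, this holds for almost all primes $n\leq N$. Likewise, given $A$ and $\epsilon$, every form $F$ as in {\rm (b)} of degree $d\geq d_0(A,\epsilon)$ satisfies $\rad F(x,y)>N^A$ for all but $O_F(N^{\epsilon})$ coprime pairs with $|x|,|y|\leq N$.
\end{cor}

One of the reasons for studying square factors is the need to pass from the discriminant of an elliptic curve to its conductor. Part (a) lets us count by conductor directly.

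\begin{cor}
Let $A,B\in\Z[T]$. Suppose that $4A^3+27B^2$ is non-zero and has $d\geq 3$ distinct roots that are not roots of $A$. Then there are only $O_{A,B}(R^{\kappa})$ integers $n$ for which $y^2=x^3+A(n)x+B(n)$ is an elliptic curve of conductor at most $R$.
\end{cor}
Indeed, let $f$ be the primitive polynomial of degree $d$ with those roots. A prime dividing $f(n)$ but not $6\operatorname{Res}(f,A)$ is a prime of multiplicative reduction, and so $\rad f(n)\ll R$.

I should say what is not achieved. The theorem does not give square-free values in any new degree. The expected exponent in (a) is about $1/d$, far below $\kappa$. Moreover, I have spent constants freely, so that the gain over \eqref{eq:ev} appears only for very large $d$.

The proof runs as follows. If small primes account for a large part of $f(n)$, a few of them nearly determine $n$. Otherwise, $f(n)$ is essentially a product of high powers of a few large primes. We factor in a number field, and show that two such factorisations cannot resemble each other.

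Several ingredients are borrowed. The treatment of small primes is a gap argument going back to Mahler \cite{Ma}. Factoring in the number field and sorting the factors into small boxes is done in \cite{Re} and \cite{OA}, following Heath-Brown \cite{HB}. Shorey \cite{Sh} observed that bounds for linear forms in logarithms improve when the numbers are close to $1$. The reduction from many logarithms to two by approximating the exponents is due to Bombieri \cite{Bo} (see also \cite{BB}), and our determinant is a small case of Laurent's \cite{Lau}. The usual bounds for linear forms lose a power of the degree of the field, which here would cancel all we gain. We avoid that loss by working at all infinite places at once.

\medskip
{\em Three tools and some notation.}
We write $h$ for the absolute logarithmic height. Besides standard algebraic number theory, we shall use \eqref{eq:ev} and two further results.

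The first is Roth's theorem \cite{Ro}, in the form
\begin{equation}\label{eq:roth}
|F(x,y)|\gg_F \max(|x|,|y|)^{d-3}
\end{equation}
for $F$ irreducible of degree $d\geq 3$ and $(x,y)\in\Z^2$ non-zero. (It is trivial when $y=1$.)

The second is a consequence of Baker's method; see Gy\H{o}ry \cite{Gy}. Let $\alpha_1,\alpha_2,\alpha_3$ be non-zero integers of a number field $L$ with sum $0$, and let $G$ be the product of the norms of the prime ideals dividing $\alpha_1\alpha_2\alpha_3$. Then
\begin{equation}\label{eq:baker}
h(\alpha_1/\alpha_3)\leq (2G)^{O_L(1)}.
\end{equation}

Until the last two paragraphs of the proof, $F$ is an irreducible form of degree $d$, and $k$ is a positive integer such that
\begin{equation}\label{eq:k}
160\,k\,(10^8k^3)^k\leq d.
\end{equation}
We may assume $R$ to be large. We put $r=\log R$ and let $H\geq r/k$. Implied constants may depend on $F$ and $k$, and $o(\cdot)$ refers to $R\to\infty$, uniformly in $H$.

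Let $c=F(1,0)$, let $\theta\ne\theta'$ be two roots of $F(x,1)$, and put $K=\Q(\theta)$, $L=\Q(\theta,\theta')$. The letter $\tau$ denotes an embedding into $\mathbb{C}$. For $\alpha\in K^*$, let $\alpha'$ be its image under $\theta\mapsto\theta'$, and write $[\alpha]=\alpha/\alpha'\in L^*$. Thus $h([\alpha])\leq 2h(\alpha)$.

By a {\em point} we mean a coprime pair $P=(x,y)$, taken up to sign. We put $|P|=\max(|x|,|y|)$ and $\xi_P=c(x-\theta y)$. This is an algebraic integer of norm $c^{d-1}F(P)$. Two points have a cross-ratio
\[\rho(P,P^*)=[\xi_P/\xi_{P^*}]
=1+\frac{(\theta-\theta')(xy^*-yx^*)}{(x-\theta'y)(x^*-\theta y^*)},\]
which equals $1$ only if $P=P^*$.

Everything will follow from a bound for points of comparable height on a short arc.

\begin{prop}
Let $\PP$ be a set of points with $e^H\leq |P|<e^{2H}$ and $\rad F(P)\leq R$. Suppose that
\begin{equation}\label{eq:arc}
|\tau\rho(P,P^*)-1|\ll e^{-H/k}\quad\text{for all $P,P^*\in\PP$ and all $\tau$.}
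\end{equation}
Then $|\PP|\leq R^{2/k+o(1)}$.
\end{prop}

For $P\in\PP$, write
\begin{equation}\label{eq:fact}
|F(P)|=u\,p_1^{e_1}\cdots p_J^{e_J},
\end{equation}
where $p_1<\dots<p_J$ are the prime factors exceeding $R^{1/k}$ and $u$ is composed of the others. Since $\rad F(P)\leq R$, we have $J\leq k$.

\medskip
{\em Small primes.}
We cannot afford to list all the small primes dividing $F(P)$, nor even the exact exponents of a few of them. We shall list only the primes with the highest exponents, and give those exponents only roughly.

\begin{lem}\label{lem:small}
At most $R^{2/k+o(1)}$ points of $\PP$ have $u\geq e^{12kH}$.
\end{lem}
\begin{proof}
Take such a point. Order the primes $p\mid u$ so that their exponents $v_p$ are non-increasing. Let $S$ be the shortest initial segment with $\sum_{p\in S}v_p\log p\geq 6H$, and let $p_0$ be its last prime.

The primes before $p_0$ contribute less than $6H$ to $\log u$. The remaining ones therefore contribute at least $6kH$, and they contribute at most $v_{p_0}r$. Hence $v_{p_0}\geq 6kH/r$. It follows that the sum of $\log p$ over the primes before $p_0$ is at most $6H/v_{p_0}\leq r/k$. Thus $\prod_{p\in S}p\leq R^{2/k}$. In particular, there are at most $R^{2/k}$ choices for $S$, and $s=|S|=o(r)$.

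For $p\in S$, let $n_p=\lfloor s v_p(\log p)/H\rfloor$. Since $\sum n_p\leq 3ds$, there are $e^{O(s)}$ choices for these integers. They determine
\[m=\prod_{p\in S}p^{\lceil n_pH/(s\log p)\rceil}.\]
This number divides $F(P)$, and $\log m\geq \sum_{p\in S}(v_p\log p-H/s)\geq 5H$.

By Hensel's lemma, $F$ has $O(1)$ zeros on the projective line modulo any prime power, and hence $e^{O(s)}$ zeros on $\mathbb{P}^1(\Z/m\Z)$. If two points of $\PP$ reduce to the same zero, then $m\mid xy^*-yx^*$. As $|xy^*-yx^*|<2e^{4H}<m$, they coincide.
\end{proof}

\medskip
{\em Numbers close to $1$ at every infinite place.}
Put
\[t=\frac{r}{k^2d}.\]
The next lemma says that a product of high powers of numbers moderately close to $1$ cannot be very well approximated by a number of much smaller height, unless the two are equal. The degree $d$ helps us through the small size of $\eta_0$.

\begin{lem}\label{lem:logs}
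Let $1\leq J\leq k$, let $e_1,\dots,e_J$ be positive integers, and let
$\rho=\gamma_0\gamma_1^{e_1}\cdots\gamma_J^{e_J}$
with $\gamma_j\in L^*$. Suppose that there are numbers $\eta_j\geq\max(h(\gamma_j),t)$, $0\leq j\leq J$, such that
\begin{equation}\label{eq:eta}
\eta_0=\frac{80kH}{d},\qquad \sum_{j=1}^J\eta_j\leq\frac{8r}{d},\qquad
H\leq\sum_{j=1}^Je_j\eta_j\leq 19H.
\end{equation}
Suppose also that, for every $\tau$,
\[|\tau\gamma_j-1|\ll e^{-t}\quad(1\leq j\leq J),\qquad |\tau\rho-1|\ll e^{-H/k}.\]
Then $\rho=1$, provided that $R$ is large enough.
\end{lem}
\begin{proof}
Set
\[M=10^8k^3,\quad \mu=\frac{16r}{dM}=\frac{16t}{10^8k},\quad
\delta=\frac1{400k},\quad W=\frac{\delta H}{\mu},\quad
\nu=\Big\lceil\frac{H}{kt}\Big\rceil.\]
Since $H/(kt)\geq d$, we have $\nu\leq 2H/(kt)$. Consequently
\begin{equation}\label{eq:sizes}
\nu=o(H),\qquad W\ll\nu,\qquad \delta W\geq\frac{39H}{kt}\geq 4\nu.
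\end{equation}

We begin by approximating the exponents. Apply Dirichlet's theorem to the numbers $e_j\mu/H$. We obtain a multiple $z$ of $\mu/H$, with $\mu/H\leq z\leq M^J\mu/H$, and integers $q_j$ with $|q_j-ze_j|\leq 1/M$. By \eqref{eq:eta} and \eqref{eq:k},
\begin{equation}\label{eq:dir}
\sum_{j=1}^J|q_j-ze_j|\eta_j\leq\frac\mu2,\qquad z\eta_0\leq\frac\mu2.
\end{equation}
The $q_j$ are not all zero, because $z\sum e_j\eta_j\geq\mu$. They are $O(1)$, because $ze_j\leq(\mu/2\eta_0)(19H/t)\ll1$. Let $b=\gamma_1^{q_1}\cdots\gamma_J^{q_J}$, and define a homomorphism $g:\Z^2\to L^*$ by
\[g(w,i)=b^w\rho^{-i}=\prod_{j=0}^J\gamma_j^{a_j},\qquad
a_0=-i,\quad a_j=wq_j-ie_j\quad(j\geq1).\]
The linear map $(w,i)\mapsto(a_0,\dots,a_J)$ is injective.

For $m=1,2$, let
\[B_m=\{(w,i)\in\Z^2:\ |w|\leq mW,\ |i-zw|\leq m\delta\}.\]
Then $B_1+B_1\subset B_2$, and distinct elements of $B_2$ have distinct $w$. Of the integers $0\leq w\leq W$, at least $\delta W$ have the fractional part of $zw$ in a common interval of length $\delta$. Subtracting one of them from each, we see that $|B_1|\geq\delta W\geq4\nu$.

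Let $Z_j$ be the maximum of $|a_j|$ on $B_2$. We have $Z_0\leq 2Wz+2\delta$ and $Z_j\leq 2W|q_j-ze_j|+2\delta e_j$ for $j\geq1$. By \eqref{eq:eta}, \eqref{eq:dir} and $\eta_0\leq H$,
\begin{equation}\label{eq:Z}
\sum_{j=0}^JZ_j\eta_j\leq 2W\mu+40\delta H=42\delta H.
\end{equation}
In particular, $i=O(1)$ on $B_2$. Moreover, every non-zero $(w,i)$ has $\sum|a_j|\eta_j\geq t$. By \eqref{eq:Z}, a line through the origin thus contains at most $84\delta H/t+1\leq 2\nu$ elements of $B_1$. Hence $B_1$ contains two linearly independent vectors.

Now take any $4\nu$ elements of $B_2$. Let $\Delta$ be the determinant whose rows correspond to them and whose columns are the values of
\[\binom wm\quad\text{and}\quad\binom wm g(w,i),\qquad 0\leq m<2\nu.\]
We claim that $\Delta=0$. Suppose not. The determinant is a Laurent polynomial in $\gamma_0,\dots,\gamma_J$ with integer coefficients, in which the exponents of $\gamma_j$ are at most $2\nu Z_j$ in absolute value. Bounding it at the finite places and using the product formula, we get from \eqref{eq:Z} that
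\begin{equation}\label{eq:lower}
\frac1{[L:\Q]}\sum_\tau\log|\tau\Delta|\geq
-2\nu\sum_{j=0}^JZ_j\big(h(\gamma_j)+h(\gamma_j^{-1})\big)\geq-0.42\,\frac{\nu H}{k}.
\end{equation}

On the other hand, fix $\tau$. We can write $\tau b=e^{\beta}$ with $\beta\ll e^{-t}$. Let $T(w)=\sum_{m<\nu}(\beta w)^m/m!$. On $B_2$ we have $\beta w\ll\nu e^{-t}$, and so
\[|e^{\beta w}-T(w)|\leq\frac{|\beta w|^{\nu}}{\nu!}e^{|\beta w|}\leq e^{-t\nu+O(\nu)}\leq e^{-H/k+O(\nu)}.\]
Also $\tau\rho^{-i}=1+O(e^{-H/k})$, since $i=O(1)$. Therefore
\[|\tau g(w,i)-T(w)|\leq e^{-H/k+O(\nu)}\quad\text{on $B_2$.}\]
For $m<\nu$, the polynomial $\binom wmT(w)$ has degree less than $2\nu$, and so gives a linear combination of the first $2\nu$ columns. Subtract it from the column $\binom wm\tau g(w,i)$. The entries of these $\nu$ columns become at most $e^{-H/k+O(\nu)}$ in absolute value, while all other entries are at most $e^{O(\nu)}$; here we use $|\binom wm|\leq 2^{|w|+m}$. By \eqref{eq:sizes},
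\[\log|\tau\Delta|\leq-\frac{\nu H}{k}+O(\nu^2)=-(1-o(1))\frac{\nu H}{k}.\]
This holds for every $\tau$, and contradicts \eqref{eq:lower}. The claim is proved.

The $4\nu$ functions are thus linearly dependent on $B_2$. In other words, there are polynomials $U,V$ over $L$, of degree less than $2\nu$ and not both zero, such that
\[U(w)=V(w)\,g(w,i)\quad\text{on $B_2$.}\]
Neither is zero, as otherwise the other would have $4\nu$ roots. Fix $(w_0,i_0)\in B_1$. Since $g$ is a homomorphism,
\[U(w+w_0)V(w)=g(w_0,i_0)\,V(w+w_0)U(w)\]
for all $(w,i)\in B_1$. Both sides have degree less than $4\nu\leq|B_1|$, so this is an identity of polynomials. Comparing leading coefficients gives $g(w_0,i_0)=1$.

The kernel of $g$ therefore contains $B_1$, and so has finite index in $\Z^2$. Hence $\rho$ is a root of unity. The field $L$ has only finitely many of them, and $\tau\rho=1+o(1)$. Thus $\rho=1$.
\end{proof}

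\medskip
{\em Large primes. Repulsion between factorisations.}
We can now prove the Proposition. By Lemma \ref{lem:small}, it is enough to count the points of $\PP$ with $u<e^{12kH}$ in \eqref{eq:fact}. For such a point, \eqref{eq:roth} gives
\begin{equation}\label{eq:mass}
(d-3)\log|P|-12kH-O(1)\leq\sum_{j=1}^Je_j\log p_j\leq 2dH+O(1).
\end{equation}
The left side is at least $dH/2$; in particular, $J\geq1$. As $\log p_j>r/k$, we also have $\sum e_j=o(H)$.

Since $R$ is large, $p_j\nmid c\disc F$. Hence $p_j\nmid y$, and $\mathfrak p_j=(p_j,\xi_P)$ is a prime ideal of $K$ of norm $p_j$. It is the only prime above $p_j$ dividing $\xi_P$, and so divides it exactly $e_j$ times. By Minkowski's theorem, there is a non-zero $\pi_j\in\mathfrak p_j$ all of whose conjugates are $O(p_j^{1/d})$. Its norm is a multiple of $p_j$. Thus $|\tau\pi_j|\asymp p_j^{1/d}$ for all $\tau$, and $(\pi_j)=\mathfrak p_j\mathfrak c_j$ with $\mathfrak c_j$ an integral ideal of bounded norm. Putting $\ell_j=\lfloor\log p_j\rfloor$, we have
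\begin{equation}\label{eq:hpi}
h(\pi_j)\leq 2\ell_j/d.
\end{equation}

Define $\alpha\in K^*$ by
\[\xi_P=\alpha\,\pi_1^{e_1}\cdots\pi_J^{e_J}.\]
The denominator of $\alpha$ divides $\prod\mathfrak c_j^{e_j}$, which has norm $e^{o(H)}$. At the infinite places, \eqref{eq:mass} gives
\[\log|\tau\alpha|\leq\log|P|-\frac1d\sum_je_j\log p_j+o(H)\leq\frac{(12k+6)H}{d}+o(H).\]
Hence
\begin{equation}\label{eq:halpha}
h(\alpha)\leq(12k+6)H/d+o(H).
\end{equation}

Identify $K\otimes\R$ with $\R^d$, and cut it into cubes of side $e^{-t}$. By the {\em type} of $P$ we mean the number $J$ together with, for each $j$, the following data:
\[\ell_j,\qquad \lfloor ke_j\ell_j/H\rfloor,\qquad\text{the cube containing } e^{-\ell_j/d}\pi_j.\]
There are $O(r)$ choices for the first and $O(1)$ for the second. As $e^{-\ell_j/d}\pi_j$ is bounded, there are $O(e^{dt})=O(R^{1/k^2})$ choices for the third. Since $J\leq k$, there are at most $R^{1/k+o(1)}$ types.

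It remains to see that two points $P$, $P^*$ of the same type coincide. Mark with a star everything belonging to $P^*$. Then $\rho(P,P^*)=\gamma_0\gamma_1^{e_1}\cdots\gamma_J^{e_J}$, where
\[\gamma_j=\Big[\frac{\pi_j}{\pi_j^*}\Big]\quad(j\geq1),\qquad
\gamma_0=\Big[\frac{\alpha}{\alpha^*}\prod_{j=1}^J(\pi_j^*)^{e_j-e_j^*}\Big].\]
Let us check the hypotheses of Lemma \ref{lem:logs}, with $\eta_0=80kH/d$ and $\eta_j=8\ell_j/d$ for $j\geq 1$. All of these are at least $t$.

For $j\geq1$, we have $h(\gamma_j)\leq\eta_j$ by \eqref{eq:hpi}. The types agree, so $|e_j-e_j^*|\ell_j<H/k$. Hence, by \eqref{eq:hpi} and \eqref{eq:halpha},
\[h(\gamma_0)\leq2\big(2(12k+6)+2\big)H/d+o(H)\leq\eta_0.\]
The inequalities in \eqref{eq:eta} follow from $\sum\ell_j\leq r$ and \eqref{eq:mass}.

Finally, $e^{-\ell_j/d}\pi_j$ and $e^{-\ell_j/d}\pi_j^*$ lie in the same cube, and their images under every embedding are $\asymp1$ in absolute value. So all conjugates of $\pi_j/\pi_j^*$ are $1+O(e^{-t})$, and the same is true of $\gamma_j$. The hypothesis on $\rho$ is \eqref{eq:arc}.

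Lemma \ref{lem:logs} gives $\rho(P,P^*)=1$, that is, $P=P^*$. The Proposition is proved.

\medskip
{\em Summing over heights and arcs.}
Take $k=\lfloor\log d/(4\log\log d)\rfloor$. As $d\to\infty$, the left side of \eqref{eq:k} is $d^{3/4+o(1)}$. Thus \eqref{eq:k} holds for all $d$ at least some absolute constant $d_1$. We first prove the Main Theorem for irreducible $f$ and $F$ of degree $d\geq d_1$, with exponent $3/k$. We divide the points with $|P|\geq R^{1/k}$ into the ranges $e^H\leq|P|<e^{2H}$, where $H=2^ir/k$, $i\geq0$.

For (a), let $F(x,y)=y^df(x/y)$ and $P=(n,1)$. There are $O(R^{1/k})$ integers with $|n|<R^{1/k}$. Any two integers in the same range satisfy $\tau\rho(P,P^*)=1+O(e^{-H})$, so the Proposition applies to all the solutions in the range at once. To bound the number of ranges, apply \eqref{eq:baker} to
\[c(n-\theta)+c(\theta'-n)+c(\theta-\theta')=0.\]
If $\rad f(n)\leq R$, then $G\leq R^{O(1)}$, and so $\log|n|\leq R^{O(1)}$. Hence only $O(r)$ ranges contain solutions. Their total number is $O(R^{3/k})$.

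For (b), there are $O(R^{2/k})$ points with $|P|<R^{1/k}$. Consider one range, with $H\leq\log N$. By Liouville's inequality, its points lie at chordal distance at least $e^{-O(H)}$ from the roots of $F$. Remove from the circle $\mathbb{P}^1(\R)$ the corresponding neighbourhoods of the real roots. On what is left, each of the functions
\[\log\frac{x-(\tau\theta)y}{x-(\tau\theta')y}\]
has total variation $O(H)$, because its derivative is at most a constant divided by the distance to the nearest root. We can therefore cut what is left into $O(He^{H/k})$ arcs, on each of which all these functions vary by at most $e^{-H/k}$. The points on one arc satisfy \eqref{eq:arc}. Applying the Proposition to each arc and summing over the $O(\log 2N)$ ranges, we get $O((NR)^{3/k})$ points in all.

Now let $F$ be any form of degree $d\geq d_1^2$ without repeated factors; in case (a), it is the form attached to $f$. If $F$ has an irreducible factor of degree at least $\sqrt d$, we apply what we have just proved to that factor. This gives an exponent $O(\log\log d/\log d)$, with an absolute constant. Otherwise, $F$ has more than $\sqrt d$ irreducible factors. A prime dividing the values of two of them at a coprime pair divides their resultant. Hence the product of the radicals of their values is $O(R)$, and the three smallest of these radicals have product $O(R^{3/\sqrt d})$. Applying \eqref{eq:ev} to each product of three factors, we find $O(R^{4/\sqrt d})$ points, which is better still.

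Lastly, for $3\leq d<d_1^2$, both statements follow from \eqref{eq:ev} once $C$ is so large that $\kappa\geq2$ in that range. This completes the proof of the Main Theorem.

\end{document}
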